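\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}\newcommand{\KK}{\mathbb K}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
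\newcommand{\ii}{\mathrm i}\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\mathsf p}\newcommand{\qq}{\mathsf q}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\im}{Im}

\title{Nahm's Equations, Cuspidal Local Systems and the Sen Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $L^2$ harmonic forms on the moduli space of solutions of Nahm's equations on an interval, for every compact simply connected group and arbitrary poles at the two ends. Such forms exist exactly when the poles are conjugate and their nilpotent orbit carries a cuspidal local system in the sense of Lusztig. Each cuspidal local system contributes the endomorphisms of its fibre. For $\mathrm{SU}(k)$ with irreducible poles this is Sen's conjecture, whose coprimality condition is thereby identified with cuspidality. The proof compares limits of the $L^2$ de Rham complex on a cone at infinity and needs no compactification.
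\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a compact simply connected Lie group and let $\sigma^0,\sigma^1:\mathfrak{su}(2)\to\fg$ be homomorphisms. The solutions of Nahm's equations on $(0,1)$ with poles $\sigma^0,\sigma^1$ form a complete hyperK\"ahler manifold $M=M(\sigma^0,\sigma^1)$, of dimension $4n$ say \cite{Don,Kr,Bi97,Bi17}. This family contains $T^*G_\CC$, the products of $G_\CC$ with Slodowy slices, and the universal centralizers. For $G=\mathrm{SU}(k)$ and irreducible poles, $M$ is the space $\tilde{\mathcal M}^0_k$ of strongly centred monopoles of charge $k$, with its natural metric up to scale \cite{Don,Nak}. The centre $\ZZ_k$ then acts by deck transformations.

Write $\cH^j(M)$ for the complex $L^2$ harmonic $j$-forms. In the monopole case these are dyonic bound states, and $S$-duality predicts the following.

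\begin{con}[Sen \cite{Sen,SS}]\label{sen}
The part of $\cH^j(\tilde{\mathcal M}^0_k)$ on which $\zeta\in\ZZ_k$ acts by $\zeta^\ell$ is one-dimensional if $j=2k-2$ and $\gcd(k,\ell)=1$. It is zero otherwise.
\end{con}

Segal and Selby \cite{SS} showed that the image of $H^*_c$ in $H^*$ has the predicted form. Hitchin \cite{Hit} proved vanishing outside the middle degree, and the conjecture for $k=2$; see also \cite{HHM}. Fritzsch, Kottke and Singer \cite{FKS} deduced the coprime case from a compactification of the moduli space as a manifold with corners, which they announced. Kottke and Rochon \cite{KR} used that compactification to treat $k=3$.

The conjecture concerns one member of the family $M(\sigma^0,\sigma^1)$ for each group of type $A$, and its arithmetic condition has no evident analogue for the others. In this paper we find the bound states for the whole family.

A homomorphism $\sigma$ determines a nilpotent element $e\in\fg_\CC$, with orbit $O_\sigma$. Let $A_\sigma$ be the centralizer of $\sigma$ in $G$. The group $A_{\sigma^0}\times A_{\sigma^1}$ acts on $M$ by isometries. An irreducible equivariant local system $\cL$ on $O_\sigma$ is \emph{cuspidal} if every proper parabolic restriction of $\IC(O_\sigma,\cL)$ vanishes \cite{Lu84}. In that case $A_\sigma$ is finite and $\cL_e$ is an irreducible representation of it.

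\begin{thm}\label{main}
Let $M=M(\sigma^0,\sigma^1)$, for any $G,\sigma^0,\sigma^1$ as above.
\begin{enumerate}
\item The map $\cH^*(M)\to H^*(M)$ is an isomorphism onto $\im(H^*_c(M)\to H^*(M))$, and this space lies in degree $2n$.
\item If $\sigma^0$ and $\sigma^1$ are not conjugate, then $\cH^*(M)=0$.
\item If $\sigma^0=\sigma^1=\sigma$, then as representations of $A_\sigma\times A_\sigma$,
\begin{equation}\label{answer}
\cH^{2n}(M)\cong\bigoplus_{\cL\text{ cuspidal on }O_\sigma}\cL_e\boxtimes\cL_e^* .
\end{equation}
\end{enumerate}
\end{thm}

The cuspidal local systems for $\mathrm{SL}_k$ are the faithful characters of $\ZZ_k$, on the regular orbit. Conjecture~\ref{sen} is therefore the simplest instance of the theorem. For $E_8$, exactly one of these moduli spaces has a bound state; it is unique, and transforms by the sign character of $S_5\times S_5$. Further examples are given in \S\ref{examples}.

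One expects a relation with the massive vacua of two-dimensional maximally supersymmetric gauge theory. These have been studied by physical methods in \cite{Wit,Kol,Eag}, on which we do not rely. For the ordinary cohomology of universal centralizers, see \cite{Jin}.

\subsection{The Method of Proof}

The difficulty is to exclude $L^2$ harmonic forms which are exact. The Taub--NUT space has one, so this cannot follow from the existence of a K\"ahler potential alone. Moreover, for general poles the geometry at infinity is more complicated than that of monopoles. In addition to clusters and collapsed tori there are Slodowy varieties, which live on intermediate scales.

We do not attempt to describe this geometry precisely. After rescaling by $R\to\infty$, the manifold maps onto a stratified cone $\cC$. Sequences of forms whose norms tend to zero, stay bounded, or are unrestricted define three complexes of sheaves
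\[
\cS_0\subset\cS_b\subset\cS_\infty
\]
on $\cC$. The last is purely topological. An $L^2$ harmonic form gives a summand of $\cS_b/\cS_0$ supported at the vertex. The Donnelly--Fefferman estimate bounds these complexes with respect to two different perversities. Together, the bounds force such a summand to be visible as a composition factor of $\cS_\infty$. Finally, parabolic restriction shows that only cuspidal factors occur at the vertex.

The use of sheaves on a space at infinity follows the tradition of \cite{CGM,HHM,KR}. Our a priori estimates adapt Donaldson's convexity argument \cite{Don}, and the use of the Green's operator in \S\ref{flows} is close to that in \cite{Bi07}.

The plan is as follows. In \S\ref{prelim} we introduce the moduli spaces and the cone. The estimates for Nahm's equations are proved in \S\ref{est}, and the three complexes are studied in \S\ref{limit}. Section~\ref{alg} is algebraic and may be read independently of the estimates. Theorem~\ref{main} is proved in \S\ref{proof}.

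\section{Geometric Preliminaries}\label{prelim}

\subsection{The Moduli Spaces}

Fix an invariant inner product on $\fg$ and a faithful unitary representation of $G$, in which we regard elements of $G_\CC$ as matrices. Write $\sigma^i$ as a triple with $[\sigma^i_2,\sigma^i_3]=\sigma^i_1$ and cyclically. We consider $\fg$-valued functions $T=(T_0,T_1,T_2,T_3)$ on $(0,1)$ for which $T_0$ and $T_a-\sigma^0_a/s-\sigma^1_a/(s-1)$ are bounded, and which satisfy
\begin{equation}\label{nahm}
\nabla T_1+[T_2,T_3]=0\quad\text{and cyclically},\qquad \nabla=\tfrac{d}{ds}+\ad T_0 .
\end{equation}
Then $M$ is the quotient by gauge transformations which are trivial at both ends. It carries the $L^2$ metric $\mathsf g$.

We use the complex structure in which $\alpha=T_0+\ii T_1$ and $\beta=T_2+\ii T_3$ are holomorphic, and call its K\"ahler form $\omega$. Put
\[
h_i=2\ii\sigma^i_1,\qquad e_i=(-1)^i(\sigma^i_2+\ii\sigma^i_3),\qquad S_i=e_i+\ker\ad e_i^* .
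\]
Thus $S_i$ is a Slodowy slice. There are a unique $x_0\in S_0$ and a unique complex gauge transformation $\gamma_0$, with $\gamma_0(0)=1$, carrying the model pair
\begin{equation}\label{model}
\big(h_0/2s,\ \Ad(s^{-h_0/2})x_0\big)
\end{equation}
to $(\alpha,\beta)$. Define $x_1,\gamma_1$ in the same way at $s=1$, and define $g\in G_\CC$ by $\gamma_0s^{-h_0/2}=\gamma_1(1-s)^{-h_1/2}g$.

\begin{thm}[\cite{Bi97}, {\cite[\S1]{Bi17}}]\label{known}
The space $M$ is a complete hyperK\"ahler manifold. As a holomorphic symplectic manifold it is the reduction
\[
\{(g,x_0,x_1)\in G_\CC\times S_0\times S_1:\ x_1=\Ad_gx_0\}
\]
of $T^*G_\CC$. In particular $2n=\dim_\CC S_0+\dim_\CC S_1$. The maps $x_0,x_1$ commute under the Poisson bracket, and each is Poisson up to sign.
\end{thm}

The symplectic leaves of $S_i$ are the components of its intersections with adjoint orbits.

\subsection{The Cone at Infinity}

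Let $\ft\subset\fg$ be a Cartan subalgebra, with Weyl group $W$. Let $\chi:\fg_\CC\to\fc=\ft_\CC/W$ be the adjoint quotient, with homogeneous components $\chi_d$. We write $t\cdot c$ for the induced scaling of $\fc$.

For $\lambda\in\mathrm{SO}(3)$, let $\beta_\lambda$ be formed from the rotated triple $\lambda(T_1,T_2,T_3)$. By \eqref{nahm}, $\chi(\beta_\lambda)$ is independent of $s$. The \emph{spectral datum} $\spec(T)$ is the map $\lambda\mapsto\chi(\beta_\lambda)$. It lies in a fixed finite-dimensional space $\EE^{\rm sp}$ of polynomial maps. Its \emph{size} $\varsigma(T)$ is the least $t$ such that $|\chi_d(\beta_\lambda)|\le t^{\deg\chi_d}$ for all $d,\lambda$.

The same formula embeds $\ft^3/W$ properly in $\EE^{\rm sp}$. Indeed, suppose that $\tau,\tau'\in\ft^3$ give the same values on an open set of $\lambda$. Then a single $w\in W$ satisfies $\beta_\lambda(\tau)=w\beta_\lambda(\tau')$ on a smaller open set, so $\tau=w\tau'$.

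For $R>0$ put $y_i=R^{-2}\Ad(R^{h_i})x_i\in S_i$, and define
\begin{align*}
\Phi_R&=(R^{-1}\cdot\spec,\ y_0,\ y_1):M\to\EE=\EE^{\rm sp}\times S_0\times S_1,\\
\pi_R&=(R^{-1}\cdot\chi(\beta),\ y_0,\ y_1):M\to\EE_\CC=\fc\times S_0\times S_1 .
\end{align*}
The map $\pi_R$ is algebraic. If $\cN$ is the nilpotent cone and $\cN_i=\cN\cap S_i$, set
\[
\cC=\ft^3/W\times\cN_0\times\cN_1\subset\EE,\qquad Z=\fc\times\cN_0\times\cN_1\subset\EE_\CC .
\]
We identify $Z$ with $\{\tau_1=0\}\subset\cC$, and let $\pi:\cC\to Z$ forget $\tau_1$. The \emph{vertex} is $o=(0,e_0,e_1)$.

The \emph{strata} of $\cC$ are the products $S=S_L\times X_0\times X_1$. Here $X_i$ is a symplectic leaf in $\cN_i$, and $S_L$ consists of the classes of triples whose centralizer in $G_\CC$ is a given Levi subgroup $L$. Let $\fz\subset\ft$ be the real form of the centre of $\fl$, and put
\[
r=r(S)=\dim\fz,\qquad m=m(S)=\dim_\CC X_0\times X_1 .
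\]
Then $\dim_\RR S=3r+2m$, and $S\cap Z$ is a complex submanifold of $\EE_\CC$ of dimension $r+m$. The stratification is locally trivial along each stratum.

Every stratum has finite fundamental group. The factor $S_L$ is the free quotient, by the relative Weyl group $W_L$, of the complement in $\fz^3$ of subspaces of codimension at least three. The normalization of $\overline X_i$ is a cone with symplectic, hence klt, singularities \cite{Pan}, and $X_i$ has complement of complex codimension at least two in it. The regional fundamental group of a klt singularity is finite \cite{Bra}, so $\pi_1(X_i)$ is finite.

\subsection{Two Perversities}

Let $D$ be the bounded derived category of sheaves of complex vector spaces on $\cC$ whose cohomology is locally constant on the strata. We do not require finite-dimensional stalks. The functions
\[
\pp(S)=-2r-m,\qquad \qq(S)=-r-m
\]
define $t$-structures on $D$ \cite[\S2.1]{BBD}. Thus $\cF\in{}^\pp D^{\le0}$ if each $i_S^*\cF$ lies in degrees $\le\pp(S)$, and $\cF\in{}^\pp D^{\ge0}$ if each $i_S^!\cF$ lies in degrees $\ge\pp(S)$. The definition for $\qq$ is the same.

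Let $\delta$ be the skyscraper sheaf at $o$. Call an object of either heart \emph{$\delta$-free} if $\delta$ is not a subquotient of it. This property passes to subobjects, quotients and extensions.

\begin{lem}\label{perv}
Let $\cF\in D$.
\begin{enumerate}
\item If $\cF\in{}^\qq D^{\le0}$, then ${}^\pp H^j(\cF)$ is $\delta$-free for $j>0$.
\item If every ${}^\qq H^j(\cF)$ is $\delta$-free, then so is every ${}^\pp H^j(\cF)$.
\item Restriction to $Z$ is exact from $\qq$ to the middle perversity, and preserves the multiplicity of $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cE=\cE_L\boxtimes\cE_0\boxtimes\cE_1$ be an irreducible local system on $S$, and let $\nu:\fz^3\to\ft^3/W$ be the natural finite map. Consider
\[
I(S,\cE)=(\nu_*\CC\otimes\cE_L)^{W_L}\boxtimes\IC(X_0,\cE_0)\boxtimes\IC(X_1,\cE_1).
\]
Suppose that a constant sheaf on $\RR^{3r}$ is placed in degree $-ar$, with $a=1$ or $2$. Along a subspace $\RR^{3r'}$ with $r'<r$, its stalk lies in degree $-ar<-ar'$, and its costalk in degree $-ar+3(r-r')>-ar'$. Hence $I(S,\cE)[2r]$ is the intermediate extension of $\cE$ for $\pp$, and $I(S,\cE)[r]$ is the intermediate extension for $\qq$.

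Since $\pi_1(S)$ is finite, every object of either heart has a finite filtration whose quotients are these simple objects tensored with vector spaces. Such a quotient is $\delta$-free unless $S=\{o\}$. The two hearts have the same simple objects up to shift, and there is no shift for $\delta$. The long exact sequences now give (1) and (2). For (3), note that $I(S,\cE)[r]$ restricts to an intersection complex on the closure of $S\cap Z$.
\end{proof}

\section{Asymptotic Estimates}\label{est}

Constants $c,C>0$ may depend on $G$, on the poles, and on a bounded set in $\EE$ or $\EE_\CC$, but never on $R$. We work in a gauge where $T_0$ is bounded by $C$ and vanishes outside $[\frac13,\frac23]$.

\subsection{A Priori Bounds}

Let $(\alpha,\beta)$ be any pair acting in a unitary representation. Put $H=\frac12(\alpha+\alpha^*)$ and $\mu=2\nabla H+[\beta,\beta^*]$. For a solution of \eqref{nahm} we have $\mu=0$. If $\zeta'+\alpha\zeta=0$ and $\beta\zeta=0$, then $\nabla\zeta=-H\zeta$, and differentiating twice gives
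\begin{equation}\label{convex}
(|\zeta|^2)''=4|H\zeta|^2+|\beta^*\zeta|^2-\langle\mu\zeta,\zeta\rangle,\qquad (\log|\zeta|^2)''\ge-|\mu| .
\end{equation}

\begin{lem}\label{interior}
If $R\ge\max(1,\varsigma(T))$, then for $a,b\in\{1,2,3\}$ and $\eta>0$,
\[
|T_a(s)|\le C\Big(R+\frac1s+\frac1{1-s}\Big),\qquad \int_\eta^{1-\eta}|[T_a,T_b]|^2\le C_\eta R^2 .
\]
\end{lem}

\begin{proof}
The function $Q=\sum_{a=1}^3|T_a|^2$ satisfies $Q''=6\sum_{a<b}|[T_a,T_b]|^2$. A commuting triple with zero spectral datum is zero. By compactness and scaling, $Q''\ge cQ^2$ wherever $Q\ge CR^2$. Comparison with $C(R^2+(s-s_0)^{-2}+(s_1-s)^{-2})$ on intervals $(s_0,s_1)$ gives the first bound. Integrating $Q''$ against a cutoff function gives the second.
\end{proof}

Suppose that $R_j\to\infty$ and $\Phi_{R_j}(T^j)\to p$. By the lemma, $T^j(s)/R_j$ approaches the commuting triples in measure. Also $\chi(y_i)\to0$. Hence $p=(\tau,n_0,n_1)$ lies in $\cC$, and
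\begin{equation}\label{measure}
(T^j_1,T^j_2,T^j_3)(s)/R_j\longrightarrow\tau\quad\text{in measure, modulo conjugation by }G .
\end{equation}

\begin{lem}\label{end}
Suppose that $\ell\le\min(\frac14,\varsigma(T)^{-1})$ and that $\ell\Ad(\ell^{-h_0/2})x_0$ lies in a bounded set. Then $\gamma_0^{\pm1}$ are bounded on $(0,\ell]$, and
\[
\int_0^\ell|T_a-\sigma^0_a/s|^2\le C/\ell .
\]
The same holds at the other end.
\end{lem}

\begin{proof}
Drop the index $0$ and rescale $(0,\ell]$ to $(0,1]$. Then $x$ is bounded, and $|T_a|\le C/s$ by Lemma~\ref{interior}. In \eqref{model} the second component is $e/s$ plus a bounded term commuting with $e^*$. Since $[e,e^*]=h$, the model has $|\mu|\le C$.

Apply \eqref{convex} to $\zeta=\gamma$, with the solution acting on the left and the model on the right. We obtain $(\log|\gamma|^2)''\ge-C$, while $(\log|\gamma|^2)'(1)\le C$. Thus $(\log|\gamma|^2)'\le C$ throughout, and $\gamma$ is bounded. So is $\gamma^{-1}$, because $\det\gamma=1$.

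The determinant condition also gives $|\gamma(s)|\ge|\gamma(0)|$. Hence $(|\gamma|^2)'\ge0$ at points arbitrarily close to $0$. Integrating the first formula of \eqref{convex} from such points yields $\int_0^1|\gamma'|^2\le C$. Finally,
\[
|\alpha-h/2s|+|\beta-e/s|\le C\big(1+|\gamma'|+|\gamma-1|/s\big),
\]
and Hardy's inequality completes the proof.
\end{proof}

\subsection{The K\"ahler Potential}

Fix $0<\eta<\frac14$ and put $J_\eta=[0,\eta]\cup[1-\eta,1]$. Let $T^\eta$ be the sum of the two poles, each multiplied by a cutoff supported in the corresponding component of $J_\eta$. Write $T=T^\eta+a$.

Consider the rotation of the $(T_3,T_1)$-plane. To preserve the poles, combine it with the gauge transformation generated by $\pm\sigma^i_2$ times the same cutoffs. The resulting vector field has the form $X=X^0+Ba$. Here $X^0$ is bounded, and $B$ is a pointwise operator bounded independently of $\eta$.

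On $M$, the field $X$ is independent of $\eta$. It preserves one K\"ahler form and rotates the other two. Its Hamiltonian $\kappa$ for the preserved form therefore satisfies $dd^c\kappa=\omega$ \cite{HKLR}. It is the restriction of the quadratic Hamiltonian of the affine field $X$, which descends because the gauge group is connected. Thus, with $L^2$ norms,
\begin{equation}\label{kappa}
\kappa=\frac12\int_\eta^{1-\eta}\big(|T_1|^2+|T_3|^2\big)+O\big(\|a\|^2_{J_\eta}\big)+O_\eta(1+\|a\|),\qquad |d\kappa|\le C_\eta(1+\|a\|).
\end{equation}
These formulae hold in any gauge. By lifting geodesics horizontally we see that $|d\kappa|$ grows at most linearly with distance. It follows from \cite{JZ,Hit} that
\begin{equation}\label{middle}
\cH^j(M)=0\quad\text{for }j\ne2n .
\end{equation}

\begin{prop}\label{compare}
The maps $\Phi_R$ are proper for $R\ge2$, and $|d\kappa|\le CR$ on the preimage of a bounded set.

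Let $R_j\to\infty$, and let $T^j\in M$ be such that $\pi_{R_j}(T^j)$ is bounded. Then $\kappa/R_j^2$ is bounded below. If one of the three sequences
\[
\Phi_{R_j}(T^j),\qquad \kappa(T^j)/R_j^2,\qquad R_j^{-1}\log|g(T^j)|
\]
is bounded, then so are the other two.
\end{prop}

\begin{proof}
Suppose first that $\Phi_R(T)$ is bounded. Lemma~\ref{interior}, together with Lemma~\ref{end} for $\ell=cR^{-2}$, gives $\|a\|\le CR$. Hence $|\kappa|\le CR^2$ and $|d\kappa|\le CR$. The element $g$ is the parallel transport of $\alpha$ over $[\ell,1-\ell]$, multiplied on either side by matrices of size $\ell^{-C}$. So $\log|g|\le CR$. Properness follows from Theorem~\ref{known}.

It remains to consider a sequence with $\pi_R$ bounded and $R'/R\to\infty$, where $R'=\varsigma(T)$. We show that $\kappa\ge cR'^2$ and $\log|g|\ge cR'$. Passing to a subsequence, $\Phi_{R'}(T)\to(\tau,e_0,e_1)$ with $\tau_2=\tau_3=0$ and $\tau_1\ne0$. Lemma~\ref{end}, with $\ell=(R^2+R')^{-1}$, gives
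\[
\|a\|^2_{J_\eta}\le C\eta R'^2+o(R'^2).
\]
For a small fixed $\eta$, \eqref{measure} and \eqref{kappa} imply $\kappa\ge cR'^2$.

Next apply \eqref{convex} to $\zeta=\beta$ in the adjoint representation. It shows that $(|\beta|^2)''\ge|[\beta,\beta^*]|^2$. By \eqref{measure} and convexity, $|\beta|=o(R')$ uniformly on compact subintervals. Consequently
\[
\int_\eta^{1-\eta}|\nabla H|=\frac12\int_\eta^{1-\eta}|[\beta,\beta^*]|=o(R').
\]
In particular the traceless Hermitian matrix $H(\eta)$ has an eigenvalue at most $-cR'$. Let $\zeta$ be the $\alpha$-parallel vector starting at a corresponding eigenvector. By \eqref{convex} for the pair $(\alpha,0)$, we have $(\log|\zeta|^2)'\ge cR'-o(R')$ on $[\eta,1-\eta]$. Parallel transport over this interval therefore has norm at least $e^{cR'}$, with $c$ independent of $\eta$. The other factors of $g$, and their inverses, have norm at most $e^{C\eta R'+o(R')}$. It suffices to take $\eta$ small.
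\end{proof}

\subsection{Flows Along the Strata}\label{flows}

Let $\mathsf D$ be the operator combining the linearization of \eqref{nahm} with the Coulomb gauge condition, so that $T_{[T]}M=\ker\mathsf D$. On $\fg\otimes\RR^4$-valued functions vanishing at the ends,
\[
\mathsf D\mathsf D^*=-\nabla^2-\sum_{a=1}^3(\ad T_a)^2 .
\]

Suppose that a function $F$ on $M$ is the restriction, near a given solution, of a function $\tilde F$ of $T$ with $L^2$ gradient $w$. We do not require $\tilde F$ to be gauge invariant away from the solutions. Write $w=\grad F+\mathsf D^*u$. Then
\begin{equation}\label{hess}
|\Hess F|\le\|\tilde F''\|+C\sup|u|,\qquad |u|''\ge-|\mathsf Dw| .
\end{equation}
The second inequality is Kato's. For the first, lift a geodesic horizontally, with velocity $v$. Its acceleration $\dot v$ is orthogonal to $\ker\mathsf D$, and $\mathsf D\dot v$ is a pointwise quadratic expression in $v$. Hence
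\[
\Hess F(v,v)=\tilde F''(v,v)+\langle u,\mathsf D\dot v\rangle,
\]
and the last term is at most $C\sup|u|\,\|v\|^2$.

\begin{lem}\label{coords}
On the preimage under $\Phi_R$ of a bounded set, each component $F$ of $\Phi_R$ satisfies $|dF|\le C/R$. If $F$ is a real linear function of $y_0$ or $y_1$, then also
\[
|\Hess F|\le CR^{-2},\qquad \|\grad F\|_{[\frac13,\frac23]}\le CR^{-2}.
\]
\end{lem}

\begin{proof}
A function $F=f(R^{-1}\cdot\chi(\beta_\lambda))$ has the extensions
\begin{equation}\label{average}
\tilde F=\int\varphi(s)\,f\big(\chi(\beta_\lambda(s)/R)\big)\,ds,\qquad \int\varphi=1 .
\end{equation}
If $\varphi$ is bounded and supported in $[R^{-1},1-R^{-1}]$, Lemma~\ref{interior} gives $\|w\|\le C/R$ and $\|\tilde F''\|\le CR^{-2}$. This deals with the spectral components.

Now let $F$ be a function of $y_0$, and drop the index. Put $\ell=cR^{-2}$ and rescale $(0,\ell]$ to $(0,1]$. If $c$ is small, Lemma~\ref{end} shows that $(\alpha-h/2s,\beta-e/s)$ is small in $L^2$. For any pair with this property, put $a=\alpha-h/2s$ and solve
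\[
\xi'+\frac{[h,\xi]}{2s}=-\frac{\ad\xi}{e^{\ad\xi}-1}\,a .
\]
Integrate the components of non-negative $\ad h$-weight from $0$, and the others from $1$. The integral kernels are bounded by $1$. The contraction principle therefore gives a small continuous solution, holomorphic in $a$, with $\xi(0)=0$. The gauge transformation $\gamma=e^\xi$ carries $h/2s$ to $\alpha$. Put
\[
x'=2\int_{1/2}^1\Ad(s^{h/2}\gamma^{-1})\beta\,ds .
\]
For a solution of \eqref{nahm}, $x'$ is conjugate to the rescaled $x$ by an element of $N=\exp\fg_{<0}$, the grading being that of $\ad h$. The action map $N\times S\to e+\fg_{\le1}$ is an isomorphism \cite[Lemma 2.1]{GG}. So $x$ is a polynomial in $x'$.

We have thus extended $F$ to the real part of a bounded holomorphic function on a ball of fixed radius in $L^2(0,1)$. By Cauchy's estimates and scaling, $\|w\|\le C\sqrt\ell$ and $\|\tilde F''\|\le C\ell$. Moreover $w$ is supported in $[0,\ell]$.

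On $[0,\ell]$ we have $|u|\le\sqrt\ell\,\|\mathsf D^*u\|\le C\ell$. On $[\ell,1]$ the function $|u|$ is convex and vanishes at $1$. Hence $\sup|u|\le C\ell$, and \eqref{hess} bounds the Hessian. Since $\mathsf D\mathsf D^*u=0$ on $[\ell,1)$, a cutoff argument gives $\|\mathsf D^*u\|_{[\frac13,\frac23]}\le C\sup|u|$. This is the last estimate.
\end{proof}

Let $p=(\tau,n_0,n_1)$ lie in $S_L\times X_0\times X_1$. Near $\tau$ the space $\ft^3/W$ is the quotient of $\ft^3$ by the Weyl group of $L$. We consider two kinds of local flow on $\cC$:
\begin{enumerate}
\item[(a)] translation of $(\lambda\tau)_2$ by multiples of $z\in\fz$, where $\lambda$ is such that $\beta_\lambda(\tau)$ has centralizer $L$;
\item[(b)] the Hamiltonian flow of a linear function on $S_0$ or $S_1$.
\end{enumerate}
The condition in (a) holds for generic $\lambda$. These flows preserve the strata, and their directions span the tangent space of the stratum at $p$.

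\begin{prop}\label{lift}
For each such flow there are a neighbourhood $U$ of $p$ and vector fields $V_R$ on $\Phi_R^{-1}(U)$ with $|V_R|\le CR$ and $|\nabla V_R|\le C$, having the following property. As $R\to\infty$, the images under $\Phi_R$ of integral curves of $V_R$ approach the flow lines, uniformly on compact sets.
\end{prop}

\begin{proof}
In case (b), take $R^2$ times the real Hamiltonian field of the corresponding function of $y_i$, with the appropriate sign. This is a complex structure applied to $R^2\grad F$, up to a constant, so Lemma~\ref{coords} gives the bounds. By Theorem~\ref{known} and the homogeneity of the bracket on $S_i$, it moves $(y_0,y_1)$ exactly by the given flow. To differentiate a spectral component, use \eqref{average} with $\varphi$ supported in $[\frac13,\frac23]$. The derivative is $O(R^2\cdot R^{-2}\cdot R^{-1})$, which tends to zero.

In case (a), the map $\fc_L\to\fc$ from the adjoint quotient of $L$ is a local isomorphism near $\beta_\lambda(\tau)$. Pairing the central part of the local inverse with $z$ gives a holomorphic function $f$. Put
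\[
F=\operatorname{Re}f(R^{-1}\cdot\chi(\beta_\lambda)),\qquad V_R=R^2\grad F .
\]
For the estimates we may rotate so that $\lambda=1$. Let $\zeta(s)$ be the complex gradient of $f\circ\chi$ at $\beta(s)/R$. It is conjugate to $z$ under $G_\CC$, commutes with $\beta$, and is $\alpha$-parallel. It is bounded on $[R^{-1},1-R^{-1}]$. By \eqref{convex},
\[
(|\zeta|^2)''\asymp\sum_{a=1}^3|[T_a,\zeta]|^2 .
\]
Equivariance of the gradient gives $|[\zeta^*,\zeta]|\le C|[\zeta^*,\beta]|/R$. On the $G_\CC$-orbit of $z$, the squared norm has a non-degenerate minimum along the $G$-orbit and no other critical points. Hence $0\le|\zeta|^2-|z|^2\le C|[\zeta^*,\zeta]|^2$ on bounded sets. Combining these facts,
\[
(|\zeta|^2)''\ge cR^2(|\zeta|^2-|z|^2).
\]
The maximum principle gives $|\zeta|^2-|z|^2\le Ce^{-cRs(1-s)}$ on $[R^{-1},1-R^{-1}]$. Now integrate $(|\zeta|^2)''$ against cutoffs on intervals of length $R^{-1}$, and use Cauchy--Schwarz. Over $[2/R,1-2/R]$ we obtain
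\[
\int|[T_a,\zeta]|\le C,\qquad \int s(1-s)|[T_a,\zeta]|\le C/R .
\]

In \eqref{average} choose $\varphi$ supported in $[2/R,1-2/R]$, constant on $[3/R,1-3/R]$, with $|\varphi'|\le CR$. Then
\[
|\mathsf Dw|\le CR^{-1}\Big(|\varphi'|+\varphi\sum_a|[T_a,\zeta]|\Big).
\]
By \eqref{hess},
\[
\sup|u|\le\int s(1-s)|\mathsf Dw|\le CR^{-2},\qquad \|\mathsf D^*u\|^2=\langle u,\mathsf Dw\rangle\le CR^{-3}.
\]
This gives the bounds on $V_R$. It also shows that $V_R$ may be replaced by $R^2w$ when differentiating components of $\Phi_R$, with an error $O(R^{-1/2})$.

The vector $R^2w$ is supported away from the intervals used to compute $y_0$ and $y_1$. So these are constant along any limiting curve. By \eqref{measure}, the derivative of any function $f'(R^{-1}\cdot\chi(\beta_{\lambda'}))$ tends to its derivative along the translation (a). Take $\lambda'$ near $\lambda$, and let $f'$ run through the components of the local inverse of $\fc_L\to\fc$, in coordinates adapted to the centre of $\fl$. These functions separate points near $\tau$, and their derivatives along the translation are constant. Hence every limiting curve is a flow line.
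\end{proof}

\section{The Limiting $L^2$ Complexes}\label{limit}

Fix $R_j\to\infty$ and a non-principal ultrafilter on the indices. Write $\Phi_j$ and $\pi_j$ for $\Phi_{R_j}$ and $\pi_{R_j}$. Norms of the $j$-th term of a sequence are taken in the metric $\mathsf g_j=R_j^{-2}\mathsf g$, with K\"ahler form $\omega_j$. Let $\KK$ be the ultrapower of $\CC$, which is a field.

Consider sequences $(w_j)$ of forms on $M$ with $w_j,dw_j\in L^2$, and with $w_j$ supported in the preimage under $\Phi_j$ of a compact set independent of $j$. Identify two sequences if they agree on a set in the ultrafilter. Call the resulting complex $\Gamma_\infty$. Let $\Gamma_b$ consist of the sequences for which $\|w_j\|+\|dw_j\|$ is bounded along the ultrafilter, and $\Gamma_0$ of those for which it tends to zero. We place forms of degree $2n+k$ in degree $k$.

By Lemma~\ref{coords}, all three are modules over $C^\infty(\EE)$, acting through $\Phi_j$. They are therefore the compactly supported sections of complexes of fine sheaves
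\[
\cS_0\subset\cS_b\subset\cS_\infty .
\]
These are supported on $\cC$, by the remark preceding \eqref{measure}.

\subsection{Constructibility}

\begin{prop}\label{constr}
The three complexes, and hence their quotients, belong to $D$.
\end{prop}

\begin{proof}
Take a point $p$ of a stratum $S$, and a flow as in Proposition~\ref{lift} which moves $p$. Near $p$ we may write $\cC=I\times Y$, where the flow is translation in the interval $I$. The coordinate $t$ on $I$ may be taken to be the restriction of a smooth function on $\EE$.

For $t_0\in I$, the vector fields $(t_0-t\circ\Phi_j)V_{R_j}$ and their covariant derivatives are uniformly bounded for $\mathsf g_j$. Their flows are uniformly bi-Lipschitz for bounded times. In the limit they cover the contraction of $I$ towards $t_0$. Pull-back by these flows, and the associated Cartan homotopy operators, therefore act on sections of each of the three complexes. It follows that restriction from $I\times Y'$ to $I'\times Y'$ is a homotopy equivalence, for every open $Y'\subset Y$ and every open interval $I'\ni t_0$ in $I$.

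Thus, near $p$, each complex is quasi-isomorphic to a pull-back from $Y$. The microsupport of its restriction to $S$ annihilates the direction of the flow. These directions span $T_pS$, so the microsupport lies in the zero section. The cohomology sheaves are then locally constant on $S$ \cite[Prop.~5.4.5]{KS}.
\end{proof}

Multiplying $\tau_1$ by a positive number preserves the strata. Hence, if $\cF\in D$ and $V\subset Z$ is open, the cohomology of $\cF$ on
\begin{equation}\label{conic}
\{p\in\cC:\ \pi(p)\in V,\ |\tau_1|<A\}
\end{equation}
is independent of $A>0$ \cite[\S3.7]{KS}. The same is true for compactly supported cohomology.

\subsection{Vanishing}

We use the estimate of Donnelly--Fefferman and Gromov \cite{DF,Gro} in the following form. Suppose that a complete K\"ahler metric is $dd^c\phi$, with $|d\phi|\le1$. Then $\Delta\ge c$ on forms outside the middle degree, where $c>0$ depends only on the dimension.

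\begin{prop}\label{vanish}
We have $\cS_0\in{}^\qq D^{\le0}$ and $\cS_\infty/\cS_b\in{}^\pp D^{\ge0}$.
\end{prop}

\begin{proof}
Fix a stratum $S$. Choose local holomorphic coordinates $(z,z')$ on $\EE_\CC$ in which $S\cap Z=\{z'=0\}$. Scale them so that the torus $\Theta=\{|z_i|=1,\ z'=0\}$, of dimension $r+m$, lies in a ball in $S$. The function
\[
\varrho=\sum_i\big(|z_i|^2+|z_i|^{-2}-2\big)+|z'|^2
\]
is plurisubharmonic and non-negative, and vanishes exactly on $\Theta$. Let $U(t,A)$ be the set \eqref{conic} with $V=\{\varrho<t\}$. These sets form a basis of neighbourhoods of $\Theta$ in $\cC$.

Fix a small $t>0$. On $\pi_j^{-1}\{\varrho<2t\}$ put
\[
\rho_j=\varrho\circ\pi_j+\theta\kappa/R_j^2-t,\qquad \Omega_j=\{\rho_j<0\},\qquad \Omega_j'=\{\rho_j\le-t/5\}.
\]
By Proposition~\ref{compare} we can choose $\theta>0$, and then $A$, so that for large $j$:
\begin{itemize}
\item $\Omega_j$ is relatively compact in $\pi_j^{-1}\{\varrho<2t\}$;
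\item the limit points of $\Phi_j(\Omega_j)$ lie in a compact subset of $U(2t,A)$;
\item $\Omega'_j$ contains the preimage under $\Phi_j$ of a fixed neighbourhood of $\overline{U(t/2,1)}$ in $\EE$.
\end{itemize}
That proposition and Lemma~\ref{coords} also give, on $\Omega_j$,
\[
\theta\omega_j\le dd^c\rho_j\le C\omega_j,\qquad |\rho_j|+|d\rho_j|\le C .
\]

The K\"ahler metric
\[
\omega'_j=dd^c\big(-\log(-\rho_j)\big)=\frac{dd^c\rho_j}{|\rho_j|}+\frac{d\rho_j\wedge d^c\rho_j}{\rho_j^2}
\]
is complete on $\Omega_j$, and its potential has gradient at most $1$. It is uniformly equivalent to $\omega_j$ on $\Omega'_j$. Its first term is comparable to $\omega_j/|\rho_j|$. Adding the second decreases the norms of forms, and multiplies the volume by at most $C/|\rho_j|$. So a form $w$ of degree $k$ satisfies
\[
|w|^2_{\omega'_j}\,dV_{\omega'_j}\le C|\rho_j|^{k-2n-1}\,|w|^2_{\omega_j}\,dV_{\omega_j}.
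\]
For $k>2n$, the operators $h_j=d^*\Delta^{-1}$ of $\omega_j'$ are therefore uniformly bounded from $L^2(\Omega_j,\omega_j)$ to $L^2(\Omega'_j,\omega_j)$. In these degrees
\begin{equation}\label{homotopy}
w=dh_jw+h_jdw\quad\text{on }\Omega'_j .
\end{equation}
It follows that the restriction map $H^k(U(2t,A);\cS_0)\to H^k(U(t/2,1);\cS_0)$ is zero for $k>0$.

Next transpose \eqref{homotopy} with respect to the wedge pairing. For $w$ of degree less than $2n$ and supported in $\Omega'_j$, we obtain $w=dh'_jw+h'_jdw$ as currents on $M$. The operators $h'_j$ are uniformly bounded in $L^2$, and their values are supported in $\overline\Omega_j$. If $\|dw_j\|$ is bounded, then $(h'_jdw_j)$ belongs to $\Gamma_b$. So the extension map
\[
H_c^k(U(t/2,1);\cS_\infty/\cS_b)\longrightarrow H_c^k(U(2t,A);\cS_\infty/\cS_b)
\]
is zero for $k<0$.

By the remark on \eqref{conic}, both conclusions remain true when $A$ and $1$ are replaced by any positive number. Shrink the neighbourhoods to $\Theta$. The direct limit in the first case, and the derived inverse limit in the second, give
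\[
H^k(\Theta;\cS_0)=0\quad(k>0),\qquad H^k_\Theta(\cC;\cS_\infty/\cS_b)=0\quad(k<0).
\]

The complexes $i_S^*\cS_0$ and $i_S^!(\cS_\infty/\cS_b)$ are constant on a ball containing $\Theta$. As $\Theta$ has cohomology in degree $r+m$, the first lies in degrees $\le-r-m$. As $\Theta$ has codimension $2r+m$ in $S$, the second lies in degrees $\ge-2r-m$.
\end{proof}

\subsection{The Unrestricted Complex}

The maps $\pi_{1/\ve}$ form an algebraic family for $\ve\in\CC^*$. Let $\Psi$ be the nearby cycle complex at $\ve=0$ of the direct images $(\pi_{1/\ve})_*\CC[2n]$. All sheaf functors are derived. Then $\Psi$ is a constructible complex on $Z$, and
\[
H^k(\Psi_p)=H^{2n+k}(\pi_R^{-1}V)
\]
for a small ball $V\subset\EE_\CC$ about $p$ and all sufficiently large $R$.

\begin{prop}\label{top}
There is a $\KK$-linear quasi-isomorphism $\cS_\infty|_Z\simeq\Psi\otimes\KK$.
\end{prop}

\begin{proof}
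We may represent $\Psi$ by germs, as $\ve\to0^+$, of forms on $\{(\ve,T):\pi_{1/\ve}(T)\in V\}$. Restriction to $\ve=1/R_j$ defines a morphism $\Psi\otimes\KK\to\cS_\infty|_Z$. We check that it is an isomorphism on the cohomology of the stalk at $p\in Z$.

Let $K_A=\pi^{-1}(p)\cap\{|\tau_1|\le A\}$. By Proposition~\ref{constr}, $H^*(K_A;\cS_\infty)$ is the cohomology of that stalk, for every $A$. No bounds are imposed in $\cS_\infty$. So this group is also the direct limit, over neighbourhoods $U$ of $K_A$ in $\EE$, of the ultraproducts of $H^{2n+*}(\Phi_j^{-1}U)$.

For a ball $V$ about $p$, consider the sets
\begin{equation}\label{truncate}
\{T:\ \pi_j(T)\in V,\ |g|\le e^{AR_j}\}.
\end{equation}
The family $\pi_R^{-1}V$ and the function $|g|$ are semialgebraic. By Hardt's triviality theorem \cite{Har}, there is a semialgebraic function of $R$ above which all sublevel sets of $|g|$ are deformation retracts of $\pi_R^{-1}V$. Such a function grows at most polynomially. Hence \eqref{truncate} is a deformation retract of $\pi_j^{-1}V$ for large $j$. The corresponding limit over $V$ is $H^*(\Psi_p)\otimes\KK$, for every $A$.

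By Proposition~\ref{compare}, these two systems are interlaced as $A\to\infty$. Both are constant in $A$, so they agree.
\end{proof}

\section{Nearby Cycles and Cuspidal Local Systems}\label{alg}

Let $\mathcal V$ be the right-hand side of \eqref{answer} if $\sigma^0=\sigma^1$, and let $\mathcal V=0$ if the poles are not conjugate. Conjugating a pole gives an isometric moduli space, so these are the only cases to consider.

\begin{prop}\label{cusp}\hfill
\begin{enumerate}
\item The total multiplicity of $\delta$ in the perverse cohomology sheaves of $\Psi$ is $\dim\mathcal V$.
\item The image of $H_c^{2n}(M)\to H^{2n}(M)$ contains the representation $\mathcal V$.
\end{enumerate}
\end{prop}

For a parabolic subgroup $P=LU$ of $G_\CC$, let $\Res_P$ and $\Ind_P$ be restriction and induction of equivariant complexes along $\fg_\CC\leftarrow\fp\to\fl$. We use the following facts \cite{Lu84,Lu86,Mir}.
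\begin{itemize}
\item On nilpotent cones both functors are exact for the middle perversity, and induction preserves semisimplicity.
\item Every non-cuspidal simple equivariant perverse sheaf on $\cN$ is a summand of one induced from a proper Levi subgroup.
\item If $\cL$ is cuspidal on the orbit of $e$, so is $\cL^*$. The centralizer of $e$ is then the product of $A_\sigma$ and a unipotent normal subgroup. Moreover $\cL$ is \emph{clean}: its extensions by $j_!$ and $j_*$ coincide.
\end{itemize}
The restrictions of $\IC(\cL)$ vanish. Adjunction and cleanness therefore give:
\begin{quote}
$(*)$\quad If $\cL$ is cuspidal, then $\cL_e$ occurs in neither the stalk nor the costalk at $e$ of a complex induced from a proper parabolic. The same holds for every simple equivariant perverse sheaf on $\cN$ other than $\IC(\cL)$.
\end{quote}
We also use the fact that $\Res_P$, being a hyperbolic localization, commutes with nearby cycles \cite{Brd,Ric}.

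\begin{proof}[Proof of Proposition~\ref{cusp}]
Let $\cK_*$ and $\cK_!$ be the two direct images of the constant sheaf under
\[
G_\CC\times\fg_\CC\to\fg_\CC\times\fg_\CC,\qquad (g,y)\mapsto(y,\Ad_gy).
\]
Pull them back to the part $\ve\ne0$ of
\[
\mathcal Y=\{(\ve,c,y_0,y_1):\ \chi(y_0)=\chi(y_1)=\ve\cdot c\}.
\]
Their nearby cycles $\hat\Psi_*$ and $\hat\Psi_!$ are $G_\CC\times G_\CC$-equivariant complexes on $\fc\times\cN\times\cN$. They are Verdier dual up to shift. The slices are transverse to all orbits, so $\Psi$ is a shift of the restriction of $\hat\Psi_*$ to $Z$.

By a \emph{constituent} we mean a composition factor of a perverse cohomology sheaf. Each constituent of $\hat\Psi_*$ has the form
\begin{equation}\label{constituent}
\cF\boxtimes\IC(O_0,\cL_0)\boxtimes\IC(O_1,\cL_1).
\end{equation}
Its restriction to $Z$ is semisimple. The restriction contains $\delta$ only if $\cF$ is the skyscraper $\delta_0$ at $0\in\fc$ and $e_i\in O_i$. In that case the multiplicity of $\delta$ is $\operatorname{rank}\cL_0\cdot\operatorname{rank}\cL_1$.

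\smallskip\noindent\emph{Step 1: if $\cF=\delta_0$, then $\cL_0$ and $\cL_1$ are cuspidal.}
By duality and symmetry, it suffices to show that $\Res_P\hat\Psi_!$ has no constituent supported over $0\in\fc$. Here $P$ is proper and the restriction is in the variable $y_0$.

By base change, $\Res_P\cK_!$ is the direct image with compact supports under
\[
G_\CC\times\fp\to\fl\times\fg_\CC,\qquad (g,y)\mapsto(\bar y,\Ad_gy),
\]
where $\bar y$ is the class of $y$ in $\fl$. In the family over $\ve\ne0$, this map factors through
\[
\mathcal Y_P=\{(\ve,\tilde c,\bar y,b)\in\CC\times\fc_L\times\fl\times(G_\CC\times_P\fp):\ \chi_L(\bar y)=\chi_L(b)=\ve\cdot\tilde c\}.
\]
The remaining map, from $\mathcal Y_P$ to the variables $(\ve,c,\bar y,y_1)$, is proper, including at $\ve=0$. So it commutes with nearby cycles.

Choose a local section of $G_\CC\to G_\CC/P$. Then $b$ is a pair $(b_0,y')$ with $y'\in\fp$. The source has coordinates $(b_0,y',q)$ with $q\in P$, and $\bar y$ is the class of $\Ad_q^{-1}y'$. The translations
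\[
(\tilde c,\bar y,y')\longmapsto(\tilde c+z,\ \bar y+\ve z,\ y'+\ve z),\qquad z\in\fz_\CC,
\]
act compatibly on source and target, and split off a factor $\fz_\CC$ from both. At $\ve=0$ they move only $\tilde c$. Hence the nearby cycles on $\mathcal Y_P$ are constant along the factor $\fz_\CC$ of $\fc_L$. This remains true after the proper direct image along $G_\CC/P$.

Finally, $\fc_L\to\fc$ is finite, so it takes intersection complexes to intersection complexes. The support of each constituent of $\Res_P\hat\Psi_!$ thus has image of dimension at least $\dim\fz>0$ in $\fc$.

\smallskip\noindent\emph{Step 2: if $\cL_0$ is cuspidal, then $\cF=\delta_0$.}
Let $c_0\ne0$. Let $L$ be the centralizer of a lift of $c_0$ to $\ft_\CC$, and choose a parabolic $P=LU$. Identify a small neighbourhood of $c_0$ with its lift to $\fc_L$. Over this neighbourhood, modify $\mathcal Y$ by replacing $y_0$ with an element $b\in G_\CC\times_P\fp$ such that $\chi_L(b)=\ve\cdot c$.

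The modification is proper, and is an isomorphism for $\ve\ne0$. For $\ve\ne0$ the element $\ad\bar y_0$ is invertible on $\fu$, so $U$ is transitive on $\bar y_0+\fu$. An equivariant complex is therefore pulled back from $\fl$ there. Nearby cycles commute with smooth pull-back and proper direct image. So $\hat\Psi_*$ is induced from $P$ near $c_0$, and has no constituent there with $\cL_0$ cuspidal.

\smallskip\noindent\emph{Step 3: multiplicities.}
Let $\cL_0,\cL_1$ be cuspidal on the orbits of $e_0,e_1$. Consider the $(\cL_0)_{e_0}\boxtimes(\cL_1)_{e_1}$-isotypic parts of the stalk and costalk of $\Psi$ at $o$. By $(*)$ and Step 2, only the constituent $\delta_0\boxtimes\IC(\cL_0)\boxtimes\IC(\cL_1)$ contributes to them. Thus the costalk maps isomorphically to the stalk on this part, and it records the multiplicity of that constituent in each degree.

The $\CC^*$-action contracting $\EE_\CC$ to $o$ lifts to $M$. Hence the stalk is $H^{2n+*}(M)$, and the costalk is $H_Y^{2n+*}(M)$, where
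\[
Y=\pi_R^{-1}(o)=\{g:\Ad_ge_0=e_1\}.
\]
If the poles are not conjugate, $Y$ is empty. If both equal $\sigma$, then $Y$ is a disjoint union of affine spaces of complex codimension $n$, indexed by $A_\sigma$. So $H_Y^*(M)$ is the regular bimodule $\CC[A_\sigma]$, placed in degree $2n$. The constituent therefore occurs once if $\cL_1\cong\cL_0^*$, and otherwise not at all.

With Step 1, this proves (1). It also shows that $H_Y^{2n}(M)\to H^{2n}(M)$ is injective on the summand $\mathcal V$.

\smallskip\noindent\emph{Step 4: compact supports.}
The map $H^*_c(M)\to H_Y^*(M)$ is obtained from $\cK_!\to\cK_*$ by restricting to $S_0\times S_1$ and taking costalks at $(e_0,e_1)$. We claim that the cone of $\cK_!\to\cK_*$ is an iterated extension of complexes induced from proper parabolics in the variable $y_0$. By $(*)$, the map is then an isomorphism on $\mathcal V$, and (2) follows.

Let $\overline G$ be the wonderful compactification of the adjoint group \cite{DP}. The graphs of the maps $\Ad_g$ extend to a vector subbundle $\mathcal B\subset\overline G\times\fg_\CC\times\fg_\CC$, which is proper over $\fg_\CC\times\fg_\CC$. Each boundary orbit fibres over some $G_\CC/P$ with $P$ proper. Over the base point of $G_\CC/P$, the fibres of $\mathcal B$ contain $\fu\times0$ and lie in $\fp\times\fg_\CC$.

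The cone is the direct image from $\mathcal B$ of the pull-back of an equivariant complex on $\partial\overline G$. Filter this complex by orbits. The direct image of each piece factors through $(G_\CC\times_P\fp)\times\fg_\CC$, where it is invariant under translation by $\fu$. It is therefore induced from $P$, as claimed.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Let $b$ be the rank of $H^{2n}_c(M)\to H^{2n}(M)$, which is the rank of the intersection form. Choose closed compactly supported $2n$-forms $v_1,\dots,v_b$ with non-degenerate intersection matrix. Let $v_1^\vee,\dots,v_b^\vee$ be the dual basis of their span, and define
\[
\Pi(w_j)=\Big(\sum_{i=1}^b\Big(\int_Mw_j\wedge v_i^\vee\Big)v_i\Big).
\]
The $L^2$ norm in the middle degree is scale invariant, and $\Phi_j\to o$ uniformly on compact sets. Hence $\Pi$ is an idempotent endomorphism of each of our three complexes of sheaves, with image supported at $o$. Denote the kernels by $\cS'_0\subset\cS'_b\subset\cS'_\infty$. As they are direct summands, Propositions~\ref{constr} and~\ref{vanish} apply to them.

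\begin{lem}\label{free}
We have $b=\dim\mathcal V$, and ${}^\pp H^0(\cS'_b/\cS'_0)$ is $\delta$-free.
\end{lem}

\begin{proof}
We have $\cS_\infty=\cS'_\infty\oplus(\delta\otimes\KK^b)$. By Lemma~\ref{perv}(3) and Propositions~\ref{top} and~\ref{cusp}(1), the total multiplicity of $\delta\otimes\KK$ in the $\qq$-cohomology of $\cS_\infty$ is $\dim\mathcal V$. By Proposition~\ref{cusp}(2), $b\ge\dim\mathcal V$. So equality holds, and every ${}^\qq H^j(\cS'_\infty)$ is $\delta$-free. By Lemma~\ref{perv}(2), so is ${}^\pp H^0(\cS'_\infty)$.

Consider the exact sequences
\begin{gather*}
{}^\pp H^{-1}(\cS'_\infty/\cS'_b)\longrightarrow{}^\pp H^0(\cS'_b)\longrightarrow{}^\pp H^0(\cS'_\infty),\\
{}^\pp H^0(\cS'_b)\longrightarrow{}^\pp H^0(\cS'_b/\cS'_0)\longrightarrow{}^\pp H^1(\cS'_0).
\end{gather*}
The first term of the first sequence vanishes by Proposition~\ref{vanish}. Thus ${}^\pp H^0(\cS'_b)$ is $\delta$-free. The last term of the second sequence is $\delta$-free by Proposition~\ref{vanish} and Lemma~\ref{perv}(1). Hence so is the middle term.
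\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{middle} we need only consider degree $2n$. Since $M$ is complete, $L^2$ harmonic forms are closed and coclosed. A closed compactly supported form is cohomologous to its harmonic projection, so the image of $\cH^*(M)\to H^*(M)$ contains that of $H^*_c(M)$ \cite[\S1]{SS}. By Lemma~\ref{free} and Proposition~\ref{cusp}(2), the latter image is $\mathcal V$ in degree $2n$. It therefore suffices to show that $\dim\cH^{2n}(M)\le b$.

Suppose not. Then there is a non-zero $u\in\cH^{2n}(M)$ with $\int u\wedge v_i=0$ for all $i$. Choose $\varphi\in C_c^\infty(\EE)$ equal to $1$ near $o$, and put $u_j=(\varphi\circ\Phi_j)u$. The norms $\|u_j\|$ are bounded. By Lemma~\ref{coords}, $\|du_j\|$ is at most a constant times the $L^2$ norm of $u$ on the support of $d(\varphi\circ\Phi_j)$. These supports leave every compact set, so $\|du_j\|\to0$.

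Thus $(u_j)$ is a closed section of $\cS'_b/\cS'_0$. It is independent of $\varphi$, and so is supported at $o$. It defines a morphism $\delta\to\cS'_b/\cS'_0$.

In the other direction, consider the ultralimit
\[
(w_j)\longmapsto\lim_j\int_Mw_j\wedge*\bar u .
\]
This vanishes on $\Gamma_0$. It vanishes on exact sequences, because $u$ is coclosed. It vanishes on bounded sequences supported away from $o$, because $u\in L^2$. So it defines a morphism $\cS'_b/\cS'_0\to\delta$.

The composite of the two morphisms is multiplication by $\|u\|^2\ne0$. Hence $\delta$ is a direct summand of $\cS'_b/\cS'_0$, and so of ${}^\pp H^0(\cS'_b/\cS'_0)$. This contradicts Lemma~\ref{free}.
\end{proof}

\subsection{Examples}\label{examples}

Lusztig's classification of cuspidal local systems \cite{Lu84} makes Theorem~\ref{main} explicit.

\begin{ex}[Monopoles]
For $\mathrm{SU}(k)$ only the regular orbit carries cuspidal local systems. Here $A_\sigma=\ZZ_k$, and they are the characters $\zeta\mapsto\zeta^\ell$ with $\gcd(k,\ell)=1$. Since $n=k-1$, formula \eqref{answer} is Conjecture~\ref{sen}. No other pair of poles gives an $L^2$ harmonic form.
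\end{ex}

\begin{ex}[Symplectic and spin groups]
For $\mathrm{Sp}(N)$ a bound state exists exactly when $N=d(d+1)/2$ and both poles have Jordan type $(2,4,\dots,2d)$. It is then unique. For $\mathrm{Spin}(N)$, some pair of poles has bound states exactly when $N$ is a square or a triangular number.
\end{ex}

\begin{ex}[Exceptional groups]
Each exceptional group has exactly one pair of poles, up to conjugacy, with $\cH^*(M)\ne0$. Both poles belong to the orbit shown.
\[
\begin{array}{c|ccccc}
G&G_2&F_4&E_6&E_7&E_8\\\hline
O_\sigma&G_2(a_1)&F_4(a_3)&E_6(a_3)&E_7(a_5)&E_8(a_7)\\
\dim_\RR M&16&48&48&84&160\\
\dim\cH^{2n}(M)&1&1&2&1&1
\end{array}
\]
\end{ex}

\begin{ex}
If $G$ is non-trivial and one pole is zero, there are no $L^2$ harmonic forms. This covers Kronheimer's metric on $T^*G_\CC$ and Bielawski's metrics on the products of $G_\CC$ with Slodowy slices. For simple $G$, the universal centralizer has $L^2$ harmonic forms only in type $A$.
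\end{ex}

\begin{rmk}
For the Taub--NUT space, the analogue of $\Psi$ has a composition factor $\delta$ although the intersection form vanishes. This factor corresponds to the exact harmonic form. Proposition~\ref{cusp} is what excludes such a phenomenon for Nahm's equations.
\end{rmk}

\end{document}
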